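\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\F{{\mathbf F}}
\def\P{{\mathbf P}}
\def\Ql{\bar{\Q}_{\ell}}
\def\OO{\mathcal{O}}
\def\EE{\mathcal{E}}
\def\AA{\mathcal{A}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Pic{\mathrm{Pic}}
\def\ad{\mathrm{ad}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Abelian varieties over function fields of genus two]
{Two-dimensional Galois modules of abelian varieties over function fields of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every irreducible two-dimensional $\ell$-adic representation of the fundamental group of a curve over a finite field is expected to come, up to a twist, from an abelian variety. For complete curves of genus $2$ in odd characteristic we prove this whenever the determinant is not a square. If the Weierstrass points are rational over $\F_q$, we prove it for a proportion $31/32-O(1/q)$ of all representations. Over $\bar{\F}_p$ the representations that come from abelian schemes are Zariski dense in the character variety for infinitely many $\ell$.
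\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, $\F_q$ a finite field of characteristic $p$, and $\ell\ne p$ a prime. The absolute Galois group of a field $K$ is denoted by $\Gal(K)$. For an abelian variety $X$ over $K$, let $\End^0_K(X)$ be its endomorphism algebra and $V_\ell(X)$ its rational Tate module. We say that $X$ is of {\sl $\GL_2$-type} if $\End^0_K(X)$ contains a number field of degree $\dim(X)$. Unless stated otherwise, representations are continuous and have coefficients in $\Ql$.

Let $C$ be a smooth projective geometrically connected curve over $\F_q$, with function field $K$, Jacobian $J$ and canonical bundle $\Omega$. Put $\bar C=C\otimes\bar{\F}_p$. The function field of $\bar C$ is a {\sl geometric field} in the sense of \cite{Z2}. Class field theory identifies the characters of finite order of $\pi_1(C)$ with those of $\Pic(C)$.

Zarhin \cite{Z1} proved that $V_\ell(X)$ is a semisimple $\Gal(K)$-module with centralizer $\End^0_K(X)\otimes\Q_\ell$, and in \cite{Z2} he examined what remains of this over geometric fields. These results concern the maps between Galois modules of abelian varieties. Here we consider the complementary problem: which Galois modules occur?

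Let $\kappa$ be the character of $\Gal(\F_q)$ that sends the arithmetic Frobenius to $\sqrt q$. We say that a representation $\rho$ of $\Gal(K)$ with determinant of finite order {\sl comes from an abelian variety} if $\rho\otimes\kappa$ is a direct summand of $V_\ell(X)\otimes\Ql$ for some $X$ over $K$. One expects this for every irreducible two-dimensional $\rho$ with finitely many ramified places. See Drinfeld's question \cite[Question 1.4]{D5} and, for trivial determinant, Conjecture R2 of Krishnamoorthy and P\'al \cite{KP}. The statement fails if $\rho$ is allowed to have arbitrary dimension \cite{BL}.

Drinfeld \cite{D1} confirmed the expectation when, at some place, $\rho$ has infinite image on inertia or is irreducible on the decomposition group. An unramified $\rho$ never has such a place, and the problem is open for representations of $\pi_1(C)$. We know of no earlier result that covers a positive proportion of them. The first case is that of genus $2$, and it is the subject of this paper.

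Let $\EE$ be the set of isomorphism classes of irreducible two-dimensional representations of $\pi_1(\bar C)$ that extend to representations $\rho$ of $\pi_1(C)$ with determinant of finite order. Two such extensions differ by a character of finite order of $\Gal(\F_q)$ \cite[Lemma 3.4]{Z2}. Hence the restriction
$$\delta:J(\F_q)\to\Ql^{*}$$
of $\det\rho$ depends only on the element of $\EE$. So does the property of coming from an abelian variety, by Lemma \ref{restr}. Let $\EE_\delta\subset\EE$ be the subset with given $\delta$. We prove the following.

\begin{thm}\label{det}
Let $C$ have genus $2$, and let $\rho:\pi_1(C)\to\GL_2(\Ql)$ be geometrically irreducible with determinant of finite order. Suppose that $\delta$ is not the square of a character of $J(\F_q)$. Then $\rho$ comes from an abelian variety of $\GL_2$-type with good reduction everywhere on $C$.
\end{thm}

\begin{thm}\label{count}
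Let $C$ have genus $2$, and let $r$ be the number of its closed Weierstrass points. The following assertions hold with absolute implied constants.
\begin{itemize}
\item[(i)] $\#\EE_\delta=q^3+O(q^2)$ for every $\delta$.
\item[(ii)] If $C$ has a Weierstrass point of odd degree, then for every $\delta$ at least $q^3/2-O(q^2)$ elements of $\EE_\delta$ come from abelian schemes of $\GL_2$-type over $C$.
\item[(iii)] The proportion of elements of $\EE$ that come from abelian schemes of $\GL_2$-type over $C$ is at least $1-2^{1-r}-O(1/q)$. If all six Weierstrass points are rational, this is $31/32-O(1/q)$.
\end{itemize}
\end{thm}

Let $\Gamma$ be the fundamental group of a closed oriented surface of genus $2$. Its $\SL_2$-character variety $\mathcal X$ over $\Ql$ is irreducible of dimension $6$ \cite{RBC}. A lifting of a curve $\bar C$ of genus $2$ to characteristic zero provides a homomorphism $\Gamma\to\pi_1(\bar C)$ with dense image.

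\begin{thm}\label{dense}
Let $\bar C$ be any curve of genus $2$ over $\bar{\F}_p$. There are infinitely many primes $\ell$ with the following property. The representations $\pi_1(\bar C)\to\SL_2(\Ql)$ that are direct summands of $V_\ell(X)\otimes\Ql$, for abelian schemes $X$ of $\GL_2$-type over $\bar C$, are Zariski dense in $\mathcal X$.
\end{thm}

\begin{thm}\label{hyper}
Let $L$ be the function field of any hyperelliptic curve of genus at least $2$ over $\bar{\F}_p$. Then there are infinitely many $L$-isogeny classes of abelian varieties of $\GL_2$-type over $L$ that have good reduction everywhere and infinite monodromy.
\end{thm}

\begin{rem}
The situation over the complex numbers is the opposite one. Lam \cite{Lam} proved that only finitely many complex curves of genus $2$ carry a rank two local system of geometric origin with infinite monodromy, and that each of them carries only finitely many.
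\end{rem}

\begin{rem}
Drinfeld \cite{D2} found an exact formula for $\#\EE$. We include the estimate (i) because its proof is needed for (ii). The density of all Frobenius-periodic representations is due to Drinfeld \cite{D4} and rests on a theorem of de Jong \cite{dJ}. In proving Theorem \ref{dense} we apply his argument to a twisted Frobenius.
\end{rem}

\begin{rem}
Goldman \cite{Go} showed that irreducible $\SL_2$-representations of $\Gamma$ are invariant under the hyperelliptic involution, so they descend to the projective line; see also \cite{HL}. Our starting point is that over $\F_q$ the invariance holds only up to a character $\chi$. If $\chi(w)=-1$ at a Weierstrass point $w$, then the descended representation is irreducible on the decomposition group below $w$. Drinfeld's theorem then applies over $\F_q(t)$.

We do not settle the question in genus $2$ completely. When $\chi(w)=1$ for all Weierstrass points $w$, the method gives nothing.
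\end{rem}

Section \ref{descent} carries out the descent. In Section \ref{cusp} we count cusp forms on a curve of genus $2$, and Section \ref{eigen} contains two lemmas on Frobenius eigenvalues. The four theorems are deduced in Section \ref{proofs}.

\section{Descent along a double cover}\label{descent}

\begin{lem}\label{restr}
Let $K'/K$ be a finite separable extension. Then $\rho$ comes from an abelian variety if and only if its restriction to $\Gal(K')$ does. In particular, this property is preserved by twists by characters of finite order.
\end{lem}

\begin{proof}
The module $\rho\otimes\kappa$ is a summand of the module induced from its restriction to $\Gal(K')$. The module induced from the Tate module of an abelian variety over $K'$ is the Tate module of its Weil restriction.
\end{proof}

\begin{lem}\label{gl2}
Let $\rho:\pi_1(C)\to\GL_2(\Ql)$ be irreducible. If $\rho$ comes from an abelian variety, then it comes from one of $\GL_2$-type with good reduction everywhere.
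\end{lem}

\begin{proof}
We may take $X$ simple over $K$. Let $Z$ be the center of the division algebra $\End^0_K(X)$, and let $m^2$ be the dimension of this algebra over $Z$. We have
$$V_\ell(X)\otimes\Ql=\bigoplus_{\iota:Z\to\Ql}V_\iota,$$
and all $V_\iota$ have the same dimension, because endomorphisms have rational traces. By \cite{Z1}, $V_\iota\cong\rho_\iota^{\oplus m}$ with $\rho_\iota$ irreducible. One of the $\rho_\iota$ is $\rho\otimes\kappa$, so $\dim(X)=m[Z:\Q]$. This is the degree of a maximal subfield of $\End^0_K(X)$.

Let $I$ be an inertia group. Then $V_\ell(X)^I$ is the rational Tate module of the special fiber of the N\'eron model \cite[Sect. 1]{ST}. Elements of $Z$ have rational traces on this space too, so $\dim V_\iota^I$ is independent of $\iota$. Since $I$ acts trivially on one $V_\iota$, it acts trivially on all of them. The N\'eron--Ogg--Shafarevich criterion gives good reduction.
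\end{proof}

We use the following result of Drinfeld.

\begin{thm}[{\cite[Part II]{D1}}]\label{drinfeld}
Let $F$ be a global function field. Let $\sigma:\Gal(F)\to\GL_2(\Ql)$ be ramified at finitely many places and have determinant of finite order. If the restriction of $\sigma$ to the decomposition group of some place $\infty$ is irreducible, then $\sigma$ comes from an abelian variety.
\end{thm}

The cuspidal automorphic representation attached to such a $\sigma$ is supercuspidal at $\infty$. Drinfeld realizes its Galois representation in $H^1$ of a finite cover of a modular curve of elliptic modules, defined by a level structure at $\infty$. The abelian variety is the Jacobian of this cover. An exposition of the supercuspidal case is given in \cite{Fl}.

\begin{thm}\label{criterion}
Let $C\to B$ be a double cover of smooth projective geometrically connected curves over $\F_q$, with involution $h$. Let $\rho:\pi_1(C)\to\GL_2(\Ql)$ be irreducible with determinant of finite order. Suppose that
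$$h^*\rho\cong\rho\otimes\chi,$$
where $\chi$ is a character of finite order of $\Pic(C)$ that kills the image of $\Pic(B)$. If $\chi(w)=-1$ for some closed ramification point $w\in C$, then $\rho$ comes from an abelian scheme of $\GL_2$-type over $C$.
\end{thm}

\begin{proof}
Put $F=\F_q(B)$, and let $\mathcal C_F\subset\mathcal C_K$ be the id\`ele class groups. By Hilbert's Theorem 90, $\mathcal C_F$ is the subgroup of $h$-invariants. Thus $x\mapsto x/h(x)$ identifies the compact group $\mathcal C_K/\mathcal C_F$ with a closed subgroup of the profinite group $\mathcal C_K^0$ of classes of degree zero. We view $\chi$ as a character of this subgroup and extend it to a character $\mu$ of finite order of $\mathcal C_K\cong\mathcal C_K^0\times\Z$. Then
$$\chi=\mu/h^*\mu. \eqno(1)$$
It follows that $h^*(\rho\otimes\mu)\cong\rho\otimes\mu$. Since $\rho$ is irreducible and $K/F$ is cyclic, $\rho\otimes\mu$ extends to a representation $\sigma$ of $\Gal(F)$. It is ramified at finitely many places and its determinant has finite order.

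Let $v$ be the place of $F$ below $w$, and let $D_w\subset D_v$ be the decomposition groups. Suppose that $\sigma(D_v)$ preserves a line, on which it acts by a character $\theta$. As $\rho$ is unramified, $\theta|_{D_w}=\mu_w u$ for an unramified character $u$ of $D_w$. Both $\theta|_{D_w}$ and $u$ are invariant under conjugation by $D_v$, and therefore so is $\mu_w$. By (1), $\chi$ is trivial on $K_w^*$. This contradicts $\chi(w)=-1$.

So $\sigma|_{D_v}$ is irreducible, and Theorem \ref{drinfeld} applies to $\sigma$. Lemmas \ref{restr} and \ref{gl2} finish the proof.
\end{proof}

For a curve of genus $2$ we always take $B=\P^1$, so that $h$ is the hyperelliptic involution. The image of $\Pic(\P^1)$ is then generated by $\Omega$.

\begin{lem}\label{invar}
Let $C$ have genus $2$, and let $\rho:\pi_1(C)\to\GL_2(\Ql)$ be geometrically irreducible with determinant $\omega$ of finite order. There is a root of unity $c$ such that $\chi=\omega^{-1}c^{\deg}$ satisfies
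$$h^*\rho\cong\rho\otimes\chi,\qquad \chi(\Omega)=1.$$
\end{lem}

\begin{proof}
Lift an equation $y^2=f(t)$ of $\bar C$ to characteristic zero. The resulting map $\Gamma\to\pi_1(\bar C)$ commutes with $h$ up to conjugation. Since $\Gamma^{\rm ab}$ is free, we can write $\rho|_\Gamma=\rho_0\otimes\xi$, where $\xi$ is a character and $\det\rho_0=1$. Goldman's theorem (\cite{Go}, \cite[Sect. 2.1]{HL}) gives $h^*\rho_0\cong\rho_0$, while $h^*\xi=\xi^{-1}$. Thus $h^*\rho$ and $\rho\otimes\omega^{-1}$ are isomorphic on $\Gamma$, and by density on $\pi_1(\bar C)$.

By Schur's lemma they differ on $\pi_1(C)$ by a character $c^{\deg}$. Taking determinants, we get $\omega\cdot h^*\omega=c^{2\deg}$. Choose a line bundle $N$ of degree $1$ on $C$. Then $N\otimes h^*N\cong\Omega$, so $\omega(\Omega)=c^2$. This proves both that $c$ is a root of unity and that $\chi(\Omega)=1$.
\end{proof}

\section{Cusp forms in genus two}\label{cusp}

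In this section $C$ has genus $2$ and all implied constants are absolute. Recall that $\#J(\F_q)$ lies between two positive constant multiples of $q^2$. Put $\tau=\#J(\F_q)[2]\le16$. The group $\Pic(C)/2\Pic(C)$ has $2\tau$ elements, which we represent by line bundles $D$ of degree $d\in\{0,1\}$.

A {\sl bundle} means a vector bundle of rank two on $C$, taken up to isomorphism. Stability is tested on subbundles defined over $\F_q$. We call $E$ {\sl good} if it is stable, $\End(E)=\F_q$, and $E\otimes N\not\cong E$ for every nontrivial $N\in\Pic(C)$. An {\sl orbit} is an orbit of $\Pic(C)$ acting by tensor product.

\begin{lem}\label{bundles}
There are $q^3+O(q^2)$ good bundles with determinant $D$. Among the remaining bundles with determinant $D$, all but $O(q^2)$ have a line subbundle $M$ with $2\deg M-d>2$.
\end{lem}

\begin{proof}
Let $E$ be stable but not good. Either $\End(E)=\F_{q^2}$, or $E$ is a module over an \'etale algebra $\OO\oplus N$ with $N$ of order $2$. In both cases $E$ is the direct image of a line bundle on a connected \'etale double cover $C'\to C$. There are at most $31$ such covers, and $D$ determines the norm of the line bundle. The norm map $\Pic^0(C')\to\Pic^0(C)$ has cokernel of order at most $2$, and $\#\Pic^0(C')=O(q^4)$. Hence there are $O(q^2)$ such $E$.

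The mass formula \cite[Sect. 2]{HN} reads
$$\sum_{\det E\cong D}\frac{q-1}{\#\Aut(E)}=q^3\zeta_C(2)=q^3+O(q^2). \eqno(2)$$
A bundle that is not stable has a line subbundle $M$ with $n=2\deg M-d\ge0$. By Riemann--Roch, the extensions of $DM^{-1}$ by a given $M$ contribute at most
$$\frac{\#H^1(M^2D^{-1})}{(q-1)\,\#H^0(M^2D^{-1})}=\frac{q^{1-n}}{q-1}$$
to (2). The sum over all such $M$ is $O(q^2)$. This proves the first assertion.

There are $O(q^2)$ line bundles $M$ with $0\le n\le2$. For them $\dim H^1(M^2D^{-1})\le1$, except in the at most $16$ cases $M^2\cong D$, where the dimension is $2$. Proportional extension classes give isomorphic bundles, and the second assertion follows.
\end{proof}

\begin{lem}\label{fixed}
The involution $h$ fixes only $O(q^2)$ orbits of good bundles of odd degree.
\end{lem}

\begin{proof}
We first work over an algebraically closed field of characteristic $\ne2$. Let $E$ be stable of odd degree, with $h^*E\cong E\otimes N$. Twisting by a square root of $N$, we arrange that $h^*E\cong E$. Since $E$ is simple, $h$ lifts to an involution of $E$. After twisting by suitable bundles $\OO(w)$, we may assume that this involution is not $-1$ on the fiber at any Weierstrass point $w$.

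Let $E_0$ be the invariant part of the direct image of $E$ on $\P^1$. Its pullback is a subsheaf of $E$ of colength $m$, where $m$ is the number of Weierstrass points at which the involution has both eigenvalues. The pullback has even degree, so $m$ is odd and $m\le5$. The bundle $E$ is recovered from $E_0$ together with a line in each of the $m$ corresponding fibers. The group $\Aut(E_0)/{\mathbf G}_m$ has dimension at least $3$. It acts on this $m$-tuple of lines with trivial stabilizer, because $E$ is simple. This leaves finitely many $E_0$ up to twist, and at most two parameters for $E$ up to twist.

Thus, in the moduli space of stable bundles of degree $1$, the locus where $h^*E$ is a twist of $E$ has dimension at most $4$. As $C$ varies, these loci form a constructible family over the scheme of separable binary sextics over $\Z[1/2]$. So each has $O(q^4)$ points over $\F_q$, with an absolute constant. A good bundle of degree $1$ is geometrically stable and is determined by its moduli point. Every orbit of good bundles of odd degree contains $\#J(\F_q)$ of them, and the lemma follows.
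\end{proof}

Let $\omega$ be a character of finite order of $\Pic(C)$. Consider $\Ql$-valued functions $f$ on bundles that satisfy $f(E\otimes N)=\omega(N)f(E)$. Such an $f$ is a {\sl cusp form} if
$$\sum_{e\in\Ext^1(M',M)}f(E_e)=0 \eqno(3)$$
for all line bundles $M,M'$, where $E_e$ is the extension with class $e$. Let $\AA(\omega)$ be the space of cusp forms.

\begin{lem}\label{dim}
We have $\dim\AA(\omega)=2q^3+O(q^2)$. The $(-1)$-eigenspace of $h$ in $\AA(1)$ has dimension at least $q^3/2-O(q^2)$.
\end{lem}

\begin{proof}
By Lemma \ref{bundles}, there are $q^3+O(q^2)$ orbits of good bundles in each parity of the degree. A bundle with $2\deg M-d>2$ is a split extension for which (3) has a single term, so cusp forms vanish on it. This gives $\dim\AA(\omega)\le2q^3+O(q^2)$.

Now let $f$ be supported on good bundles. For each of the $2\tau$ representatives $D$, impose the conditions
$$\sum_{\det E\cong D}f(E)=0,\qquad\sum_{\det E\cong D}f(E)\,\#\Hom(M,E)=0\quad(\deg M=d-1). \eqno(4)$$
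These are $O(q^2)$ linear conditions. We claim that they make $f$ a cusp form.

The second equality in (4) then holds for all $M$. If $\deg M\ge d$, stability gives $\#\Hom(M,E)=1$, and we use the first equality. If $\deg M\le d-2$, put $M^{\dagger}=DM^{-1}\Omega^{-1}$, which has degree at least $0$. By Serre duality and Riemann--Roch, the ratio $\#\Hom(M,E)/\#\Hom(M^\dagger,E)$ is independent of $E$, so we are reduced to the previous cases.

Let $s(M,E)$ be the number of embeddings of $M$ in $E$ as a subbundle. We have
$$\#\Hom(M,E)-1=\sum_{Z\ge0}s(M(Z),E),$$
where $Z$ runs through the effective divisors. Descending induction on $\deg M$ gives $\sum_Ef(E)s(M,E)=0$ for all $M$. When $MM'\cong D$, the sum (3) is a multiple of $\sum_Ef(E)s(M,E)/\#\Aut(E)$. It vanishes, since every good bundle has $q-1$ automorphisms. The other pairs $M,M'$ are twists of these, which proves the claim.

The lower bound for $\dim\AA(\omega)$ follows. By Lemma \ref{fixed}, the functions on good orbits of odd degree with $h^*f=-f$ form a space of dimension $q^3/2+O(q^2)$. Imposing (4) on them gives the last assertion.
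\end{proof}

\section{Frobenius eigenvalues}\label{eigen}

Let $C$ have genus $2$, with all Weierstrass points rational. Fix one of them, $w$, and embed $C$ in $J$ by $x\mapsto x-w$. Let $\alpha_1,\dots,\alpha_4$ be the Frobenius eigenvalues of $C$.

Let $Q=q^n$, and let $\nu:J(\F_Q)\to\bar{\Q}^*$ be a nontrivial character. We extend it to $\Pic(C\otimes\F_Q)$ by $\nu(w)=1$. Its $L$-function is
$$1+a_\nu T+QT^2=(1-\beta_\nu T)(1-Q\beta_\nu^{-1}T),\qquad a_\nu=\sum_{x\in C(\F_Q)}\nu(x).$$
Since $h$ acts on $J$ as $-1$, we have $a_{\nu^{-1}}=a_\nu$.

\begin{lem}\label{indep}
For some $Q$ and some nontrivial $\nu$ of odd order, no positive power of $\beta_\nu$ lies in the field $E_0=\Q(\alpha_1,\dots,\alpha_4)$.
\end{lem}

\begin{proof}
Suppose the contrary. Let $S$ consist of $2$, $p$ and the primes ramified in $E_0$. Let $\Q_S$ be the maximal extension of $\Q$ unramified at all primes outside $S$, and let $U$ be the group of roots of unity of order prime to $S$. Then $\Q_S\cap\Q(U)=\Q$. So there is an automorphism $j$ of $\Q_S(U)$ that fixes $\Q_S$ and inverts $U$.

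Let $\nu\ne1$ take values in $U$, and put $\beta=\beta_\nu$. We claim that $a_\nu$ is rational or divisible by $\sqrt Q$. Since $\beta$ is a unit away from $p$ and has a power in $E_0$, we have $\beta^N\in\Q_S$ for some $N$ prime to $S$. The degree of $\beta$ over $\Q_S(U)$ divides the odd number $N$ and is at most $2$. Thus $\beta\in\Q_S(U)$.

Write $j(\beta)/\beta=\zeta^{-2}$ with $\zeta\in U$, so that $\gamma=\beta/\zeta$ is fixed by $j$. For $g$ in the abelian group $\Gal(\Q_S(U)/\Q_S)$, the element $g(\gamma)/\gamma\in U$ is fixed by $j$, hence equals $1$. Therefore $\gamma\in\Q_S$. Since $j$ fixes $a_\nu$, the number $j(\beta)=\zeta^{-1}\gamma$ is either $\beta$ or $Q/\beta$. In the first case $\zeta=1$ and $a_\nu\in\Q_S\cap\Q(U)=\Q$. In the second case $\gamma^2=Q$ and $a_\nu=-\gamma(\zeta+\zeta^{-1})$. The claim is proved.

The number $a_{\nu^2}$ is a conjugate of $a_\nu$. So for a fixed prime $\mathfrak p$ of $\bar\Q$ above $p$ we obtain
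$$a_{\nu^2}\equiv a_\nu\pmod{\mathfrak p}. \eqno(5)$$

Now let $n$ run through the large primes. The $S$-primary part of $J(\F_Q)$ is then equal to the $S$-primary part $\Delta$ of $J(\F_q)$. For $z\in J(\F_Q)/\Delta$, let $m(z)$ be the number of points of $C(\F_Q)$ above $z$. This quotient has order prime to $2p$, so Fourier inversion turns (5) into
$$m(2z)\equiv m(z)\pmod p.$$
A nontrivial translate of $C$ meets $C$ in a finite set. Hence $m(x)=1$ for all but boundedly many $x\in C(\F_Q)$, and for these $x$ we get $2x\in C+\Delta$. Letting $n$ grow, we see that multiplication by $2$ maps $C$ onto a translate of $C$. A separable surjection between curves of genus $2$ is an isomorphism. But this map sends all six Weierstrass points to $0$, a contradiction.
\end{proof}

\begin{lem}\label{order}
After replacing $\F_q$ by a finite extension, there is a nontrivial character $\nu$ of $J(\F_q)$ of odd order with the following property. For infinitely many primes $\lambda$ of the number field $E$ generated by the $\alpha_i$, $\beta_\nu$ and the values of $\nu$, all $\alpha_i$ have odd order modulo $\lambda$, while $\beta_\nu$ has even order.
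\end{lem}

\begin{proof}
Take $\nu$ from Lemma \ref{indep} and replace $\F_q$ by $\F_Q$. A further extension, with $\nu$ composed with the norm, raises all eigenvalues to a common power. So we may assume that the group $A$ generated by the $\alpha_i$ and $\beta_\nu$ is torsion-free. It is the direct product of $\langle\alpha_1,\dots,\alpha_4\rangle$ and the infinite cyclic group $\langle\beta_\nu\rangle$.

By Kummer theory (see \cite{Ri}), the Galois group of $E(\mu_{2^\infty},A^{1/2^\infty})/E$ is open in $\Hom(A,\Z_2)\rtimes\Z_2^*$. For large integers $a>b$ it therefore contains the element $(u,1+2^a)$, where $u(\alpha_i)=0$ and $u(\beta_\nu)=2^b$. By Chebotarev's theorem, this element is the Frobenius of infinitely many $\lambda$ in $E(\mu_{2^{a+1}},A^{1/2^a})/E$. For such $\lambda$, the multiplicative group of the residue field has $2$-part of order $2^a$. The $\alpha_i$ are $2^a$th powers in this group, and $\beta_\nu$ is not.
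\end{proof}

\section{Proofs of main results}\label{proofs}

We write $\epsilon$ for the character $(-1)^{\deg}$.

\begin{proof}[Proof of Theorem \ref{det}]
As $\delta$ is not a square, it takes the value $-1$ at a point of order $2$ in $J(\F_q)$. This point is the class of $\OO(W)\otimes\Omega^{-1}$ for a unique sum $W$ of two distinct geometric Weierstrass points. By uniqueness, $W$ is defined over $\F_q$. The character $\chi$ of Lemma \ref{invar} kills $\Omega$ and restricts to $\delta^{-1}$ on $J(\F_q)$. Hence $\chi(W)=-1$.

For every closed Weierstrass point $w$ the divisor $2w$ comes from $\P^1$, so $\chi(w)=\pm1$. It follows that $\chi(w)=-1$ for some closed point $w$ of $W$. Now apply Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
(i) Extend $\delta$ to a character $\omega$ of finite order of $\Pic(C)$. By the Langlands correspondence \cite{D3,Laf}, the space $\AA(\omega)$ has a basis of Hecke eigenforms $f_\rho$, indexed by the irreducible two-dimensional representations $\rho$ of $\pi_1(C)$ with determinant $\omega$.

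A geometrically reducible $\rho$ among these is induced from a character of $\Pic(C\otimes\F_{q^2})$ with prescribed restriction to $\Pic(C)$. There are at most $\#J(\F_{q^2})/\#J(\F_q)=O(q^2)$ of them. Each element of $\EE_\delta$ has exactly two extensions with determinant $\omega$, of the form $\rho$ and $\rho\otimes\epsilon$. So (i) follows from Lemma \ref{dim}.

(ii) If $\delta$ is not a square, use (i) and Theorem \ref{det}. If $\delta$ is a square, a twist reduces us to $\delta=1$, and we take $\omega=1$. The first Whittaker coefficient
$$\sum_{e\in H^1(\Omega)}\psi(e)f_\rho(E_e)$$
of a cuspidal eigenform is nonzero. Here $\psi$ is a nontrivial character of $H^1(\Omega)=\F_q$. The bundles $E_e$ with $e\ne0$ are all isomorphic, so by (3) this coefficient equals $\frac{q}{q-1}f_\rho(\Omega\oplus\OO)$. We may therefore normalize by $f_\rho(\Omega\oplus\OO)=1$, and then $h^*f_\rho=f_{h^*\rho}$.

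Thus the number of $\rho$ with $h^*\rho\not\cong\rho$ is twice the dimension of the $(-1)$-eigenspace of $h$. By Lemma \ref{dim} it is at least $q^3-O(q^2)$. These $\rho$ give at least $q^3/2-O(q^2)$ elements of $\EE_1$. For a geometrically irreducible one, Lemma \ref{invar} gives $\chi=c^{\deg}$ with $c^2=1$ and $c\ne1$. So $\chi=\epsilon$, and Theorem \ref{criterion} applies at a Weierstrass point of odd degree.

(iii) The squares make up a fraction $1/\tau$ of all $\delta$. The group $J(\F_q)[2]$ consists of the Galois-stable sets of geometric Weierstrass points of even cardinality, modulo taking complements. If all closed Weierstrass points have even degree, then $\tau=2^{r-1}$. By (i) and Theorem \ref{det}, the proportion not covered is at most $1/\tau+O(1/q)$. Otherwise $\tau=2^{r-2}$, and (ii) lowers this bound to $1/(2\tau)+O(1/q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
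Choose a model $C/\F_q$, a character $\nu$ and a prime $\lambda$ as in Lemma \ref{order}. We require that the residue characteristic $\ell$ of $\lambda$ divide neither $2p$ nor the order of $\nu$. This leaves infinitely many $\ell$. Let $k$ be the residue field of $\lambda$, and put $O=W(k)$.

{\sl Step 1: the deformation ring.} Put $\Pi=\pi_1(\bar C)$. The Galois group over $\F_q(t)$ of the maximal unramified extension of $K$ is $\Pi\rtimes(\langle h\rangle\times\hat\Z)$. The second factor is the decomposition group below $w$, and $\hat\Z$ is generated by the Frobenius of $w$. Put $\Pi'=\Pi\rtimes\langle h\rangle$, and let $\eta$ be the nontrivial character of $\Pi'/\Pi$.

Let $\mu$ be the square root of $\nu$ of odd order. Let $\bar\sigma:\Pi'\to\GL_2(k)$ be induced from the reduction of $\mu|_\Pi$. It is absolutely irreducible with determinant $\eta$, and its trace-zero adjoint representation is
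$$\ad(\bar\sigma)=\eta\oplus{\rm Ind}_\Pi^{\Pi'}\nu.$$
The involution $h$ acts as $-1$ on $H^1(\bar C,k)$ and as $1$ on $H^2(\bar C,k)$. Therefore
$$H^2(\Pi',\ad(\bar\sigma))=0,\qquad H^1(\Pi',\ad(\bar\sigma))=H^1(\bar C,k)\oplus H^1(\bar C,\nu). \eqno(6)$$
So the universal ring for deformations of $\bar\sigma$ with determinant $\eta$ is $R=O[[t_1,\dots,t_6]]$. It is topologically generated by traces.

Two commuting automorphisms act on $R$: conjugation $\phi$ by the Frobenius of $w$, and the involution $s:\sigma\mapsto\sigma\otimes\eta$. On the two summands of the tangent space (6), the involution $s$ acts as $1$ and $-1$. Up to inversion, the eigenvalues of $\phi$ are the reductions of the $\alpha_i$ on the first summand, and of $\beta_\nu$ and $q/\beta_\nu$ on the second.

By the choice of $\lambda$, there is $e>0$ with $\alpha_i^e\equiv1$ and $\beta_\nu^e\equiv-1$. Then $q^e\equiv1$ as well, because $q$ is a product of two of the $\alpha_i$. After multiplying $e$ by a power of $\ell$, the automorphism
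$$\Psi=\phi^es$$
acts trivially on the tangent space. It follows that $\Psi^{\ell^n}$ tends to the identity of $R$ as $n\to\infty$.

{\sl Step 2: density of fixed points.} Here we follow \cite{D4}. Let $I_n$ be the ideal generated by the six elements $\Psi^{\ell^n}(t_i)-t_i$. By Step 1, $\bigcap_nI_n=0$.

The deformation over $R/I_n$ is fixed by $\Psi^{2\ell^n}=\phi^{2e\ell^n}$. Let $Y$ be the complement of the six branch points in $\P^1$, over the field with $q^{2e\ell^n}$ elements. As $\ell$ is odd, we can scale an intertwining matrix to be congruent to $1$ and to have determinant $1$. This extends our deformation to a representation of $\pi_1(Y)$ with determinant $\eta$.

A theorem of de Jong \cite[Th. 1.2 and 3.5]{dJ} says the following for odd $\ell$. If a two-dimensional residual representation of $\pi_1(Y)$ is absolutely irreducible on the geometric fundamental group, then its deformation ring with fixed determinant is finite over $O$. That ring maps onto $R/I_n$, since $R$ is generated by traces. So $R/I_n$ is finite over $O$. Being cut out by six equations, it is also flat over $O$.

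Let $\sigma$ be a $\Ql$-point of $R/I_n$. The tangent space of $(R/I_n)[1/\ell]$ at $\sigma$ lies in the Frobenius invariants of
$$H^1(\Pi',\ad(\sigma))\subset H^1(\bar C,\ad(\sigma)).$$
The sheaf $\ad(\sigma)$ is pure of weight $0$ by \cite{Laf}, so this cohomology is pure of weight $1$ by \cite{De}. Hence the tangent space vanishes, and $R/I_n$ is reduced. We conclude that no nonzero element of $R\otimes_O\Ql$ vanishes on the set $\Sigma$ of all $\Ql$-points of all the rings $R/I_n$.

{\sl Step 3: the fixed points come from abelian schemes.} Let $\sigma\in\Sigma$ be fixed by $\Psi^{\ell^n}=\phi^{e\ell^n}s$ but not by $s$. Then $\sigma\not\cong\sigma\otimes\eta$, so $\sigma|_\Pi$ is irreducible. There is an integral matrix $P$ of determinant $1$ with
$$P\sigma(g)P^{-1}=\eta(g)\,\sigma(\phi^{e\ell^n}(g))\qquad(g\in\Pi').$$
Put $Q=q^{e\ell^n}$. Sending the Frobenius of $w$ over $\F_Q$ to $P$, we extend $\sigma|_\Pi$ to a representation
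$$\rho:\pi_1(C\otimes\F_Q)\to\SL_2(\Ql).$$
Taking $g=h$, we see that $P$ and $\sigma(h)$ anticommute. Thus $\sigma(h)$ gives an isomorphism $h^*\rho\cong\rho\otimes\epsilon$. Since $\epsilon(\Omega)=1$ and $\epsilon(w)=-1$, Theorem \ref{criterion} shows that $\rho$ comes from an abelian scheme of $\GL_2$-type.

{\sl Step 4: conclusion.} Let $u$ be a regular function on $\mathcal X$ that vanishes on the representations of Step 3, and let $\tilde u\in R\otimes_O\Ql$ be its pullback. Choose $i$ with $s(t_i)\ne t_i$. Then $\tilde u\cdot(s(t_i)-t_i)$ vanishes on $\Sigma$, and so $\tilde u=0$.

Take any point $\sigma$ as in Step 3. The tangent map
$$H^1(\Pi',\ad(\sigma))\to H^1(\Gamma,\ad(\sigma))$$
is injective, because $\Gamma$ is dense in $\Pi$. Both $R[1/\ell]$ and $\mathcal X$ are smooth of dimension $6$ at the points in question, so their completed local rings over $\Ql$ are isomorphic. Since $\mathcal X$ is irreducible, $u=0$.
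\end{proof}

\begin{proof}[Proof of Theorem \ref{hyper}]
View $L$ as a quadratic extension of $\bar{\F}_p(t)$. Choose six of its branch points, and let $C_0$ be the double cover of $\P^1$ branched exactly there. Apply the preceding proof to $C_0$. The representations whose image is not Zariski dense in $\SL_2$ lie in a proper closed subset of $\mathcal X$. So for a suitable $\ell$ we get infinitely many geometrically distinct $\rho$ as in Step 3 with Zariski dense geometric image.

Take one of them and enlarge its field of constants to a finite field $\F$ of even degree over it, over which $L$ is defined. Now $h^*\rho\cong\rho$, so $\rho$ extends to a representation $\sigma$ of $\Gal(\F(t))$. By Lemma \ref{restr}, $\sigma$ comes from an abelian variety. It is unramified outside the six points, and at each of them inertia acts through its quotient of order $2$.

Hence the restriction of $\sigma$ to the model of $L$ over $\F$ is unramified everywhere. It is geometrically irreducible, with infinite geometric image. By Lemma \ref{gl2}, it comes from an abelian variety of $\GL_2$-type with good reduction everywhere.

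An irreducible representation of $\Gal(L)$ has at most two extensions to $\Gal(\bar{\F}_p(t))$. We have therefore obtained infinitely many distinct irreducible $\Gal(L)$-modules. A single isogeny class accounts for only finitely many of them.
\end{proof}

\end{document}
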